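\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\bra}[1]{\langle#1\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Fifth and higher order KdV equations]{Low regularity well-posedness for non-integrable fifth and higher order KdV equations on $\R$}
\author{Claude}
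\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fifth-order Korteweg--de Vries (KdV) equation with arbitrary real coefficients,
\[\pt u-\px^5u+a_1u^2\px u+a_2\px u\,\px^2u+a_3u\px^3u=0,\qquad (t,x)\in\R\times\R .\]
We prove that it is locally well-posed in $H^s(\R)$ for $s\ge-\frac14$, and globally well-posed in the same range in the Hamiltonian case $a_2=2a_3$. For general coefficients, well-posedness was known for $s\ge2$.

More generally, every equation of order $2j+1\ge5$ with the scaling of the KdV hierarchy is locally well-posed for $s\ge\frac{2j-5}4$, where the known range was $s>4j-\frac92$. The Hamiltonian ones are globally well-posed in the energy space. The flow map is analytic once the low frequencies of the data are fixed, and for generic coefficients this fails below $\frac{2j-5}4$. The proof combines a normal form with a parametrix that absorbs the low frequencies of the data and satisfies the smoothing and maximal function estimates without loss.
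\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The Korteweg--de Vries (KdV) equation
\[\pt u+\px^3u-6u\px u=0\]
generates an infinite hierarchy of commuting Hamiltonian flows. The next flow is the case $(a_1,a_2,a_3)=(-30,20,10)$ of
\begin{equation}\label{eq:5}
\begin{cases}
\pt u-\px^5u+a_1u^2\px u+a_2\px u\,\px^2u+a_3u\px^3u=0,\qquad (t,x)\in\R\times\R,\\
u(0,x)=u_0(x)\in H^s(\R).
\end{cases}
\end{equation}
Here $u$ and the $a_i$ are real. Other coefficients give the Sawada--Kotera and Kaup--Kupershmidt equations and, up to lower order terms, models for water waves \cite{Benney,Olver}. When $a_2=2a_3$ the equation is Hamiltonian and conserves
\[\int u^2\,dx\qquad\text{and}\qquad\int\frac12(\px^2u)^2+\frac{a_3}2u(\px u)^2-\frac{a_1}{12}u^4\,dx,\]
but in general it is not integrable. We ask how much of the low regularity theory survives without integrability.

We treat all orders at once. Let $n=2j+1\ge5$ and consider
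\begin{equation}\label{eq:n}
\begin{cases}
\pt u=(-1)^j\px^nu+F(u,\px u,\dots,\px^{n-2}u),\qquad (t,x)\in\R\times\R,\\
u(0,x)=u_0(x)\in H^s(\R),
\end{cases}
\end{equation}
where $u$ is real and $F$ is a real polynomial without constant term. The \emph{weight} of a monomial $\px^{k_1}u\cdots\px^{k_d}u$ is $2d+k_1+\dots+k_d$. We assume throughout:
\begin{itemize}
\item[(H1)] every monomial of $F$ has weight at most $n+2$;
\item[(H2)] every linear or quadratic monomial of $F$ contains an odd number of derivatives.
\end{itemize}
If all weights equal $n+2$, then (H2) is automatic, and we obtain the generalized KdV hierarchy of Gr\"unrock \cite{Gr} and Kenig and Pilod \cite{KP2}. No divergence form or conservation law is assumed.

The main obstacle is the term $u\px^{n-2}u$. A wave of frequency $N$ travels a distance $N^{2j}$ in unit time, and this term shifts its phase by a multiple of $N^{-1}\int u\,dx$, the integral being taken along the way. Even for smooth $u\in L^2$ the shift can be of size $N^{j-1}$. As a result the flow map is not $C^2$ on any $H^s(\R)$ \cite{Pilod}; see also \cite{Kwon} for the failure of uniform continuity.

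Our main result is the following. Set
\[s_n=\frac{n-6}4=\frac{2j-5}4 .\]

\begin{theorem}\label{thm:main}
Let $s\ge s_n$ and $R_0>0$. There is $T=T(s,R_0)>0$ with the following properties.
\begin{itemize}
\item[(a)] For every $u_0\in H^s(\R)$ with $\norm{u_0}_{H^{s_n}}<R_0$, the problem \eqref{eq:n} has a distributional solution
\[u\in X^s(T)\subset C([-T,T];H^s(\R)),\]
and it is the only solution in $X^{s_n}(T)$.
\item[(b)] The map $u_0\mapsto u$ is continuous from $H^s$ to $X^s(T)$.
\item[(c)] There is $\Xi=\Xi(s,R_0)$ such that this map is real analytic on each set of such data whose Fourier transforms coincide on $[-\Xi,\Xi]$.
\end{itemize}
In particular, \eqref{eq:5} is locally well-posed in $H^s(\R)$ for all $s\ge-\frac14$ and all $a_1,a_2,a_3\in\R$.
\end{theorem}

\begin{remark}
The space $X^s(T)$, defined in Section \ref{sec:prelim}, is built from smoothing and maximal function norms and does not depend on the data. It contains every solution in $C([-T,T];H^\infty)$. Since $T$ depends only on $s$ and the $H^{s_n}$ norm, higher regularity persists as long as the $H^{s_n}$ solution exists. Thus our flow is the unique continuous extension of the smooth flow.
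\end{remark}

Conservation laws now give global solutions.

\begin{corollary}\label{cor:energy}
Suppose that \eqref{eq:n} has the form $\pt u=\px\,\delta H/\delta u$ with
\[H(u)=\int\tfrac12(\px^ju)^2+h(u,\dots,\px^{j-1}u)\,dx,\]
where the monomials of the polynomial $h$ have degree at least $2$ and weight at most $n+3$. Then \eqref{eq:n} is globally well-posed in $H^s(\R)$ for $s\ge j$. If $n=5$, this holds for $s\ge0$.
\end{corollary}

For \eqref{eq:5} we can go below $L^2$ and cover the whole range of the local theory.

\begin{theorem}\label{thm:global}
If $a_2=2a_3$, then \eqref{eq:5} is globally well-posed in $H^s(\R)$ for all $s\ge-\frac14$.
\end{theorem}

Let us review earlier work. Local well-posedness of \eqref{eq:5} was obtained by Ponce \cite{Ponce} for $s\ge4$ and by Kwon \cite{Kwon} for $s>\frac52$. Guo, Kwak and Kwon \cite{GKK} and Kenig and Pilod \cite{KP1} reached $s\ge2$ with short time $X^{s,b}$ spaces. For higher orders, Kenig and Pilod \cite{KP2} obtained $s>4j-\frac92$, which is far above the energy space. To our knowledge these were the best results in $H^s(\R)$ for general coefficients.

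More was known under additional conditions on the low frequencies, which make the problem semilinear. Kenig, Ponce and Vega \cite{KPV94} worked in weighted spaces and Gr\"unrock \cite{Gr} in Fourier--Lebesgue spaces. Kato \cite{Kato} reached $s\ge-\frac14$ for \eqref{eq:5} when $|\xi|^{-1/4}\wh u_0$ is square integrable near the origin. Gr\"unrock pointed out that the Miura map suggests the exponent $\frac{2j-5}4$, the analogue of the exponent $-\frac34$ for KdV \cite{KPV96}, but that Picard iteration in $H^s$ cannot give it. Theorem \ref{thm:main} attains this exponent.

The equations of the KdV hierarchy itself are well-posed in $H^{-1}(\R)$, by work of Killip and Vi\c san \cite{KV}, Bringmann, Killip and Vi\c san \cite{BKV}, and Klaus, Koch and Liu \cite{KKL}. These proofs use commuting flows and require the exact coefficients. On $\T$, Kwak \cite{Kwak} proved local well-posedness of the fifth-order equation for $s\ge2$. This was lowered to $s\ge0$ in the integrable case \cite{KM}, and to $s\ge1$, $s>\frac{35}{64}$ and $s>\frac12$ for general coefficients \cite{KT,Mc,Shin}. Without integrability, therefore, less was known on the line than on the circle.

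Our last result shows that the exponent $s_n$ is optimal for Theorem \ref{thm:main}(c). It involves an explicit nonzero polynomial $\Lambda$ in the coefficients of $F$, defined in \eqref{eq:Lambda}. For \eqref{eq:5},
\begin{equation}\label{eq:Lambda5}
\Lambda=-a_1+\tfrac1{30}\big(2a_2^2-11a_2a_3+11a_3^2\big).
\end{equation}

\begin{theorem}\label{thm:sharp}
Let $\Lambda\ne0$, $s<s_n$, $t>0$ and $\Xi>0$. Let $u^{(3)}$ be the cubic term in the expansion of the solution in powers of $u_0$. Then the estimate
\[\norm{u^{(3)}(t)}_{H^s}\le C\norm{u_0}_{H^s}^3\]
fails for real $u_0\in H^\infty$ with $\wh u_0=0$ on $[-\Xi,\Xi]$.
\end{theorem}

A statement of this type for $n=5$ appears in \cite{Kato}. We do not claim that continuity of the flow fails below $s_n$; for the integrable hierarchy it persists down to $H^{-1}$.

We now outline the proof of Theorem \ref{thm:main}. Let $P_1$ be the projection to frequencies $|\xi|\lesssim1$ and let $S(t)$ be the linear flow. By H\"older's inequality, the phase shift described above is bounded if the low frequencies lie in $L^p$, where
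\begin{equation}\label{eq:p}
p=\frac{2j}{2j-1}.
\end{equation}
We make a normal form transformation $z=u-B(u,u)$ which involves only frequencies $|\xi|\ge1$, and so has no singularity. The key observation is that
\[P_1z-S(t)P_1u_0\in L^p_xL^\infty_t\qquad\text{for } s\ge s_n .\]
Thus the only non-perturbative coefficient is the known function $S(t)P_1u_0$. We put it into the linear operator. For this operator we construct a parametrix with phase $t\omega(\xi)+x\xi+\rho(\xi)\int_0^xP_1u_0$, where $\omega$ is the dispersion relation and $\rho$ is a real symbol of order $-1$. The last term of the phase is unbounded, but its difference quotients in $x$ are bounded. This suffices to prove the linear estimates on a time interval independent of the frequency. A contraction argument finishes the proof. For Theorem \ref{thm:global} we use that a Hamiltonian equation \eqref{eq:5} differs from an integrable one by a multiple of $\px(u^3)$, so that the perturbation determinant is almost conserved.

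Several ingredients come from earlier work. Normal forms were introduced in dispersive equations by Shatah \cite{Shatah}, and were applied to the periodic fifth-order equation in \cite{KT,Mc}. A gauge built from the low frequencies of the data was used for Benjamin--Ono type equations in \cite{IK,HIKK}. The norms are those of Kenig, Ponce and Vega \cite{KPV93}, and the exponent \eqref{eq:p} also occurs in \cite{Gr}. The global argument combines the conservation laws of \cite{KVZ,BKV} with the correction terms and rescaling of the $I$-method \cite{CKSTT}.

Section \ref{sec:prelim} contains notation and function spaces, and Section \ref{sec:sharp} the proof of Theorem \ref{thm:sharp}. The linear and nonlinear estimates are in Sections \ref{sec:linear} and \ref{sec:nonlinear}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the global results in Section \ref{sec:energy}.

\section{Preliminaries}\label{sec:prelim}
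Implicit constants may depend on $n$, on the regularity index, and on an upper bound for the coefficients of $F$. We write $D=-i\px$, $\bra x=(1+|x|^2)^{1/2}$ and $\wh f(\xi)=\int e^{-ix\xi}f\,dx$. The \emph{spectrum} of a function is the support of its Fourier transform in $x$. A $d$-linear operator has \emph{symbol} $m$ if it maps $(e^{ix\xi_1},\dots,e^{ix\xi_d})$ to $m(\xi_1,\dots,\xi_d)e^{ix(\xi_1+\dots+\xi_d)}$.

The letters $N,M$ denote numbers in $\{1,2,4,\dots\}$. Fix a smooth even $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\chi_1=\chi$ and $\chi_N(\xi)=\chi(\xi/N)-\chi(2\xi/N)$ for $N\ge2$. We write
\[u_N=P_Nu=\chi_N(D)u,\qquad P_{\le M}=\chi(D/M),\qquad \psi_N=\chi_{N/2}+\chi_N+\chi_{2N}\quad(\chi_{1/2}=0).\]
Note that $\psi_N=1$ on $\supp\chi_N$.

We rewrite \eqref{eq:n} as
\begin{equation}\label{eq:main}
\cL u=\cN(u):=Q(u,u)+R(u),\qquad \cL=\pt-i\omega(D),\qquad S(t)=e^{it\omega(D)} .
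\end{equation}
Here $\omega(\xi)=\xi^n+\cdots$ is a real odd polynomial. The operator $Q$ has symbol $iq$, where $q$ is a real, symmetric, odd polynomial of degree at most $n-2$. The term $R$ is a sum of monomials of degree $d\ge3$ with at most $n+2-2d$ derivatives. Since $q(\xi,-\xi)=q(-\xi,\xi)=-q(\xi,-\xi)$, we have
\begin{equation}\label{eq:div}
q=(\xi_1+\xi_2)q_\flat,\qquad Q=\px Q_\flat,
\end{equation}
where the symbol $q_\flat$ of $Q_\flat$ is a polynomial of degree at most $n-3$.

The resonance function factors as
\begin{equation}\label{eq:Omega}
\Omega(\xi_1,\xi_2):=\omega(\xi_1)+\omega(\xi_2)-\omega(\xi_1+\xi_2)=-\xi_1\xi_2(\xi_1+\xi_2)E(\xi_1,\xi_2),
\end{equation}
with a polynomial $E$ of degree $n-3$. The top degree part of $E$ is positive away from the origin. Indeed, it is even and symmetric in $\xi_1,\xi_2,-\xi_1-\xi_2$, so we may take $\xi_1,\xi_2\ge0$, where positivity follows from the binomial theorem.

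If $u$ solves \eqref{eq:n} and $1/\lambda$ is dyadic, then
\begin{equation}\label{eq:scaling}
u^\lambda(t,x)=\lambda^2u(\lambda^nt,\lambda x)
\end{equation}
solves the equation in which each monomial of weight $w$ is multiplied by $\lambda^{n+2-w}\le1$. Moreover $\norm{u^\lambda(0)}_{H^{s_n}}\le\lambda^{5/4}\norm{u_0}_{H^{s_n}}$, because $s_n\ge-\frac14$. From Section \ref{sec:linear} on, we may therefore assume that the lower order coefficients of $\omega$ are so small that
\begin{equation}\label{eq:E}
E(\xi_1,\xi_2)\sim|(\xi_1,\xi_2)|^{n-3}\qquad\text{for }|(\xi_1,\xi_2)|\ge\tfrac12 .
\end{equation}
All constants are uniform under further rescaling. The reflection $(t,x)\mapsto(-t,-x)$ preserves (H1) and (H2), so it suffices to consider positive times.

Space-time norms are taken over $I\times\R$, with $I=[0,1]$ unless stated otherwise. Define
\begin{align*}
\norm v_{X_N}&=\norm v_{L^\infty_tL^2_x}+N^j\norm v_{L^\infty_xL^2_t}+N^{-n/4}\norm v_{L^2_xL^\infty_t}+N^{-1/4}\norm v_{L^4_xL^\infty_t},\\
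\norm f_{Y_N}&=\inf_{f=f_1+f_2}\Big(N^{-j}\norm{f_1}_{L^1_xL^2_t}+N^{n/4}\norm{f_2}_{L^2_xL^1_t}\Big).
\end{align*}
Let $X^s\subset C(I;H^s)$ and $Y^s$ be the Banach spaces with norms
\[\norm u_{X^s}^2=\sum_NN^{2s}\norm{u_N}_{X_N}^2,\qquad \norm f_{Y^s}^2=\sum_NN^{2s}\norm{f_N}_{Y_N}^2 .\]
We write $X^s(T)$ when $I=[-T,T]$. In both spaces $P_{\le M}$ converges strongly to the identity. A function $u\in X^{s_n}$ is a \emph{solution} if \eqref{eq:main} holds in the sense of distributions, with $\cN(u)=\lim_M\cN(P_{\le M}u)$. Lemma \ref{lem:rough} shows that this limit always exists.

Put $c_N(u)=N^{s_n}\norm{u_N}_{X_N}$. Since $s_n=\frac n4-\frac32\ge-\frac14$, the definitions and Bernstein's inequality give
\begin{equation}\label{eq:basic}
\norm{u_N}_{L^2_xL^\infty_t}\le N^{3/2}c_N(u),\quad \norm{u_N}_{L^4_xL^\infty_t}\le N^{1/2}c_N(u),\quad \norm{u_N}_{L^\infty_{t,x}}\lesssim N^{3/4}c_N(u).
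\end{equation}
By H\"older's inequality,
\begin{equation}\label{eq:interp}
\norm v_{L^r_xL^2_t}\le N^{-j(1-2/r)}\norm v_{X_N}\quad(2\le r\le\infty),\qquad \norm f_{Y_N}\le N^{n/4}\norm f_{L^2_{t,x}} .
\end{equation}
For fixed $M$ and $|t|\le1$, the kernel of $S(t)P_{\le M}$ is $O(\bra x^{-2})$. Hence, if $g$ and $f$ have spectrum in a fixed bounded set and $1\le r_1\le r_2\le\infty$, Young's inequality yields
\begin{equation}\label{eq:low}
\Big\|S(t)g+\int_0^tS(t-t')f(t')\,dt'\Big\|_{L^{r_2}_xL^\infty_t}\lesssim\norm g_{L^{r_1}}+\norm f_{L^{r_1}_xL^1_t}.
\end{equation}

As in \cite{Tao}, we treat multilinear operators as averages of products of translates. We say that $\mathcal T$ \emph{has size $A$} on a class of functions if, on that class,
\[\mathcal T(f_1,\dots,f_d)(x)=\int\prod_{i=1}^df_i(x-y_i)\,d\nu(y)\qquad\text{with }|\nu|(\R^d)\lesssim A .\]
Such an operator obeys H\"older's inequality in mixed norms, with constant $O(A)$. Sizes multiply under composition. If the symbol is supported in $\{|\xi_i|\lesssim N_i\}$ and satisfies $|\partial^\alpha m|\lesssim_\alpha A\prod N_i^{-\alpha_i}$, then the operator has size $A$. This criterion may also be applied after a linear change of the frequency variables.

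\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}
Let $ir_3$ be the symmetric symbol of the cubic part $R_3$ of $R$. Let $q^\circ,\Omega^\circ,r_3^\circ$ be the homogeneous parts of $q,\Omega,r_3$ of degrees $n-2$, $n$, $n-4$. By \eqref{eq:div} and \eqref{eq:Omega}, $b^\circ=q^\circ/\Omega^\circ$ is smooth where $\xi_1\xi_2\ne0$. Define
\begin{equation}\label{eq:Lambda}
\Lambda=3r_3^\circ(1,1,-1)+2q^\circ(2,-1)b^\circ(1,1)+4q^\circ(0,1)b^\circ(1,-1).
\end{equation}
For \eqref{eq:5} we have $2q_\flat=a_2\xi_1\xi_2+a_3(\xi_1^2-\xi_1\xi_2+\xi_2^2)$, $E=5(\xi_1^2+\xi_1\xi_2+\xi_2^2)$ and $3r_3=-a_1(\xi_1+\xi_2+\xi_3)$. This gives \eqref{eq:Lambda5}.

The first three terms of the expansion are determined by $u^{(1)}=S(t)u_0$ and
\[\cL u^{(2)}=Q(u^{(1)},u^{(1)}),\qquad \cL u^{(3)}=2Q(u^{(2)},u^{(1)})+R_3(u^{(1)}),\qquad u^{(2)}(0)=u^{(3)}(0)=0 .\]
Therefore $u_0\mapsto S(-t)u^{(3)}(t)$ is given by the trilinear operator with symbol
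\begin{equation}\label{eq:third}
i\int_0^t\Big[(r_3+\wt r)e^{it'\Omega_3}-\wt r\,e^{it'\Omega(\xi_1+\xi_2,\xi_3)}\Big]dt',\qquad \wt r=2q(\xi_1+\xi_2,\xi_3)\frac{q(\xi_1,\xi_2)}{\Omega(\xi_1,\xi_2)},
\end{equation}
where $\Omega_3=\sum\omega(\xi_i)-\omega(\sum\xi_i)$.

Let $N\to\infty$ and $\delta=N^{-(n-2)/2}/\log N$. Let $\wh u_0$ be the indicator function of $\{||\xi|-N|\le\delta\}$. Fix an output frequency $\xi$ with $|\xi-N|\le\delta$. The contributing triples $(\xi_1,\xi_2,\xi_3)$ lie near the three permutations of $(N,N,-N)$, and they form three regions of equal area $\sim\delta^2$. On each region $\wt r=O(N^{n-4})$, and $N^{4-n}(r_3+\wt r)$ converges uniformly to a constant. The three constants add up to $\Lambda$. By Taylor's formula, $\Omega_3=O(N^{n-2}\delta^2)=o(1)$.

On the other hand, $|\Omega(\xi_1+\xi_2,\xi_3)|\sim|\xi_1+\xi_2|N^{n-1}$. This tends to infinity uniformly outside the set $|\xi_1+\xi_2|\le\delta/N$, which has area $o(\delta^2)$. So the second term in \eqref{eq:third} contributes $o(N^{n-4}\delta^2)$. We conclude that $|\wh{u^{(3)}}(t,\xi)|\gtrsim|\Lambda|tN^{n-4}\delta^2$, and
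\[\frac{\norm{u^{(3)}(t)}_{H^s}}{\norm{u_0}^3_{H^s}}\gtrsim|\Lambda|t\,\frac{N^{n-4+s}\delta^{5/2}}{N^{3s}\delta^{3/2}}=|\Lambda|t\,\frac{N^{2(s_n-s)}}{\log N}\to\infty .\]
This proves Theorem \ref{thm:sharp}.

\section{Linear estimates}\label{sec:linear}
Let $\phi\in L^2$ be real, with spectrum in $[-2,2]$ and $\norm\phi_{L^2}\le\varepsilon\ll1$. Put $a=S(t)\phi$. By \eqref{eq:low}, every $x$-derivative of $\phi$ and of $a$ is $O(\varepsilon)$ in $L^2_xL^\infty_t\cap L^\infty_{t,x}$. We consider
\[L_\phi v=\cL v-\wt Q(a,v),\]
where $\wt Q$ has symbol $i\wt q$, and $\wt q$ is a real odd polynomial of degree at most $n-2$, not necessarily symmetric.

\begin{proposition}\label{prop:linear}
Let $\sigma\in\R$ and let $\varepsilon=\varepsilon(\sigma)$ be small. For $g\in H^\sigma$ and $f\in Y^\sigma$, the problem $L_\phi v=f$, $v(0)=g$ has a unique solution $v=\cS_\phi(g,f)$ in $C(I;H^\sigma)$. It satisfies
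\begin{equation}\label{eq:linear}
\norm v_{X^\sigma}\lesssim\norm g_{H^\sigma}+\norm f_{Y^\sigma}.
\end{equation}
For fixed $(g,f)$, the map $\phi\mapsto\cS_\phi(g,f)$ is continuous from $L^2$ to $X^\sigma$.
\end{proposition}

We first work at a single frequency $N>N_0$, where $N_0$ is a large constant independent of $\varepsilon$. Let $\Sigma=\{N/8\le|\xi|\le8N\}$. For $\xi\in\Sigma$ and $|\eta|\le4$ put
\begin{equation}\label{eq:rho}
\varrho(\eta,\xi)=\frac{\eta\,\wt q(\eta,\xi)}{\Omega(\eta,\xi)}=-\frac{\wt q(\eta,\xi)}{\xi(\xi+\eta)E(\eta,\xi)},\qquad \rho(\xi)=\varrho(0,\xi).
\end{equation}
These functions are real, and $|\partial_\eta^k\partial_\xi^l\varrho|\lesssim N^{-1-l}$. Define
\[\Phi(x)=\int_0^x\phi,\qquad \Theta(t,x,\xi)=t\omega(\xi)+x\xi+\Phi(x)\rho(\xi),\]
and, for an amplitude $c(t,x,\xi)$,
\[W_c(t)h(x)=\frac1{2\pi}\int_\Sigma e^{i\Theta(t,x,\xi)}c(t,x,\xi)\wh h(\xi)\,d\xi .\]
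A \emph{bump} is a smooth function $m(\xi)$ supported in $\Sigma$ with $|m^{(k)}|\lesssim_kN^{-k}$. The estimates below use finitely many of these bounds. If $m_1,m_2$ are bumps, then $W_{m_1}(t)W_{m_2}(t')^*$ has kernel $K_{m_1\overline{m_2}}(t-t',x,y)$, where
\[K_m(t,x,y)=\frac1{2\pi}\int e^{i[t\omega(\xi)+(x-y)(\xi+\mu\rho(\xi))]}m(\xi)\,d\xi,\qquad \mu=\frac{\Phi(x)-\Phi(y)}{x-y}.\]
All that we use about $\mu$ is the bound $|\mu|\le\norm\phi_{L^\infty}\lesssim\varepsilon$.

\begin{lemma}[Kernel estimates]\label{lem:kernel}
Let $m$ be a bump and $|t|\le1$. Then
\begin{equation}\label{eq:k1}
|K_m(t,x,y)|\lesssim k(t,x-y):=N\big(1+N|x-y|+N^n|t|\big)^{-4}\qquad\text{if }t(x-y)\ge0 .
\end{equation}
In all cases,
\begin{equation}\label{eq:k2}
|K_m(t,x,y)|\lesssim k^*(x-y),\qquad k^*(x):=N\bra{Nx}^{-4}+(N/|x|)^{1/2}\mathbf 1_{|x|\lesssim N^{n-1}} .
\end{equation}
\end{lemma}

\begin{proof}
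On $\Sigma$ we have $\omega'\sim N^{n-1}$, $|\omega''|\sim N^{n-2}$ and $1+\mu\rho'\sim1$. Let $A=|x-y|+N^{n-1}|t|$. The $l$-th derivative of the phase is $O(N^{1-l}A)$ for $l\ge1$. The first derivative has modulus $\gtrsim A$, unless $t(x-y)<0$ and $|x-y|\sim N^{n-1}|t|$. Outside this exceptional case, integration by parts gives the bound $k(t,x-y)$. In the exceptional case, the second derivative has modulus at least
\[|t\omega''|-|(x-y)\mu\rho''|\gtrsim|x-y|/N,\]
since $\rho''=O(N^{-3})$ and $N>N_0$. Van der Corput's lemma then gives $(N/|x-y|)^{1/2}$.
\end{proof}

For a space-time norm $\mathcal Z$, we write $c=O_{\mathcal Z}(A)$ if $c$ is smooth on $I\times\R\times\Sigma$ and
\[\sup_{\xi\in\Sigma}\norm{(N\partial_\xi)^lc(\cdot,\cdot,\xi)}_{\mathcal Z}\lesssim_lA\qquad\text{for all }l\ge0.\]

\begin{lemma}[Smoothing and maximal function estimates]\label{lem:W}
Let $\norm g_{L^2}+\norm f_{Y_N}\le1$ and
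\begin{equation}\label{eq:h}
h(t)=W_{\psi_N}(0)^*g+\int_0^tW_{\psi_N}(t')^*f(t')\,dt' .
\end{equation}
Then $h\in C(I;L^2)$ has spectrum in $\supp\psi_N$, and $\norm{h(t)}_{L^2}\lesssim1$. Moreover:
\begin{itemize}
\item[(a)] If $c=O_{L^\infty_{t,x}}(1)$, then $\norm{W_c(t)h(t)}_{X_N}\lesssim1$. Also $\norm{W_c(t)h_0}_{L^2}\lesssim\norm{h_0}_{L^2}$ for every $h_0$ with spectrum in $\supp\psi_N$.
\item[(b)] If $c=O_{L^1_xL^\infty_t}(N^{n-1})$, then $\norm{W_c(t)h(t)}_{Y_N}\lesssim1$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Homogeneous estimates.} For a bump $m$ we claim that
\begin{equation}\label{eq:hom}
\norm{W_m(t)h_0}_{X_N}\lesssim\norm{h_0}_{L^2}.
\end{equation}
The $L^\infty_tL^2_x$ bound follows from $TT^*$, Schur's test and \eqref{eq:k1} at time $0$. For the $L^\infty_xL^2_t$ bound, fix $x$, substitute $\tau=\omega(\xi)$ and use Plancherel's theorem in $t$; this works because $\Theta$ is real. The two maximal bounds follow from $TT^*$ and \eqref{eq:k2}. For $L^2_xL^\infty_t$ we use $\norm{k^*}_{L^1}\lesssim N^{n/2}$. For $L^4_xL^\infty_t$ we use $k^*\lesssim(N/|x|)^{1/2}$ and the Hardy--Littlewood--Sobolev inequality.

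The bound on $h$ is dual to \eqref{eq:hom}. Continuity of $h$ follows because $\norm{\mathbf 1_{[t_1,t_2]}f}_{Y_N}\to0$ as $t_2-t_1\to0$.

\emph{Retarded estimates.} We next prove (a) when $c=m$ is a bump. The $L^\infty_tL^2_x$ norm and the contribution of $g$ are already controlled. It remains to bound
\begin{equation}\label{eq:ret}
\iint\mathbf 1_{t>t'}K_{m\psi_N}(t-t',x,y)f(t',y)\,dt'dy
\end{equation}
in the other three norms.

Suppose first that $f\in L^1_xL^2_t$. If we replace $\mathbf 1_{t>t'}$ by $\mathbf 1_{x<y}$, then \eqref{eq:ret} becomes
\[\int\mathbf 1_{x<y}\,W_m(t)h_y(x)\,dy,\qquad \wh{h_y}(\xi)=\psi_N(\xi)\int_Ie^{-i\Theta(t',y,\xi)}f(t',y)\,dt' .\]
Plancherel's theorem gives $\norm{h_y}_{L^2}\lesssim N^{-j}\norm{f(\cdot,y)}_{L^2_t}$. By Minkowski's inequality and \eqref{eq:hom}, this term is $O(N^{-j}\norm f_{L^1_xL^2_t})$ in $X_N$. The difference $\mathbf 1_{t>t'}-\mathbf 1_{x<y}$ vanishes unless $(t-t')(x-y)\ge0$. So by \eqref{eq:k1} the error is dominated by the space-time convolution $k*|f|$. Young's inequality gives the same bound for it, since
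\[\norm k_{L^\infty_xL^1_t}\lesssim N^{-2j},\qquad \norm k_{L^2_{t,x}}\lesssim N^{-j},\qquad \norm k_{L^4_xL^2_t}\lesssim N^{-j+1/4}.\]
The operator with $\mathbf 1_{t<t'}$ in place of $\mathbf 1_{t>t'}$ is handled in the same way, using $\mathbf 1_{x>y}$.

Now let $f\in L^2_xL^1_t$. The two maximal bounds follow from \eqref{eq:k2} and Young's inequality, since $\norm{k^*}_{L^1}\lesssim N^{n/2}$ and $\norm{k^*}_{L^{4/3}}\lesssim N^{(n+1)/4}$. The $L^\infty_xL^2_t$ bound is dual to the bound $L^1_xL^2_t\to L^2_xL^\infty_t$ just proved for the operator with $\mathbf 1_{t<t'}$.

\emph{General amplitudes.} Let $\wt\psi$ be a bump equal to $1$ on $\supp\psi_N$. Expand $c\wt\psi$ in a Fourier series in $\xi\in[-8N,8N]$. On functions with spectrum in $\supp\psi_N$ this gives
\[W_c(t)=\sum_{\nu\in\mathbb Z}c_\nu(t,x)W_{m_\nu}(t),\qquad m_\nu(\xi)=e^{i\pi\nu\xi/(8N)}\wt\psi(\xi).\]
The bump constants of $m_\nu$ grow polynomially in $\nu$. If $c=O_{\mathcal Z}(A)$, then $\norm{c_\nu}_{\mathcal Z}\lesssim_lA\bra\nu^{-l}$ for all $l$. This proves (a). Part (b) follows from
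\[\norm{c_\nu w}_{Y_N}\le N^{-j}\norm{c_\nu}_{L^1_xL^\infty_t}\norm w_{L^\infty_xL^2_t}\le N^{1-n}\norm{c_\nu}_{L^1_xL^\infty_t}\norm w_{X_N}.\qedhere\]
\end{proof}

By (b), errors that are quadratic in $\phi$ are harmless. We now choose the amplitude so that the errors linear in $\phi$ cancel exactly.

\begin{lemma}[Approximate solution]\label{lem:approx}
For every dyadic $N\ge1$ there is a linear map $(g,f)\mapsto v\in C(I;L^2)$, defined on $L^2\times Y_N$, such that $v$ has spectrum in $\{\bra\xi\sim N\}$ and
\[\norm v_{X_N}+\varepsilon^{-1}\norm{v(0)-\psi_N(D)g}_{L^2}+\varepsilon^{-1}\norm{L_\phi v-\psi_N(D)f}_{Y_N}\lesssim\norm g_{L^2}+\norm f_{Y_N}.\]
\end{lemma}

\begin{proof}
By density we may assume that $f$ is smooth and compactly supported. Normalize the right-hand side to be $1$. If $N\le N_0$, let $v$ solve $\cL v=\psi_N(D)f$, $v(0)=\psi_N(D)g$. Then \eqref{eq:low} bounds $v$, and $\wt Q(a,v)$ is $O(\varepsilon)$ in $L^2_{t,x}$, as required.

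Let $N>N_0$. Define $\beta(t,x,\xi)$ through its Fourier transform in $x$:
\[\wh\beta(t,\eta,\xi)=\frac{\varrho(\eta,\xi)e^{it\omega(\eta)}-\varrho(0,\xi)}\eta\,\wh\phi(\eta).\]
The quotient is smooth for $|\eta|\le4$, and its derivatives $\partial_\eta^k(N\partial_\xi)^l$ are bounded uniformly in $t\in I$ and $\xi\in\Sigma$. Hence $|\px^k(N\partial_\xi)^l\beta|\lesssim\bra\cdot^{-2}*|\phi|$. It follows that
\begin{equation}\label{eq:factors}
\px^k\beta,\ \ \rho\,\px^k\phi,\ \ \px^ka\ =O_{L^2_xL^\infty_t\cap L^\infty_{t,x}}(\varepsilon)\qquad\text{for each }k\ge0 .
\end{equation}
With $h$ as in \eqref{eq:h}, put $w(t)=W_{1+\beta}(t)h(t)$. Then $w\in C(I;L^2)$ and $\norm w_{X_N}\lesssim1$ by Lemma \ref{lem:W}. Furthermore
\[w(0)=U(0)g,\qquad L_\phi w=U(t)f(t)+W_r(t)h(t),\]
where
\[U(t)=W_{1+\beta}(t)W_{\psi_N}(t)^*,\qquad r=e^{-i\Theta}L_\phi\big(e^{i\Theta}(1+\beta)\big).\]

\emph{The residual $r$.} We have $e^{-i\Theta}De^{i\Theta}=D+\xi+\rho\phi$ and $e^{-i\Theta}\pt e^{i\Theta}=\pt+i\omega(\xi)$. Expand $r$ as a polynomial in $\beta,\rho\phi,a$ and their derivatives. The constant term vanishes. The linear term is
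\[\pt\beta-i\big(\omega(\xi+D)-\omega(\xi)\big)\beta-i\rho\,\frac{\omega(\xi+D)-\omega(\xi)}D\phi-i\wt q(D,\xi)a .\]
By the definition of $\beta$, its Fourier transform in $x$ equals $i\big(\Omega\varrho/\eta-\wt q\big)(\eta,\xi)\,\wh a(t,\eta)$, which is zero by \eqref{eq:rho}. Each remaining term is a product of at least two factors from \eqref{eq:factors} and a polynomial in $\xi$ of degree at most $n-1$. Thus $r=O_{L^1_xL^\infty_t}(\varepsilon^2N^{n-1})$, and $\norm{W_rh}_{Y_N}\lesssim\varepsilon^2$ by Lemma \ref{lem:W}(b).

\emph{The operator $U(t)$.} Its kernel is
\[\frac1{2\pi}\int e^{i(x-y)(\xi+\mu\rho(\xi))}\big(1+\beta(t,x,\xi)\big)\psi_N(\xi)\,d\xi .\]
By the proof of \eqref{eq:k1}, the part containing $\beta$ is $O(\varepsilon N\bra{N(x-y)}^{-4})$. In the other part regard $\mu$ as a parameter. At $\mu=0$ we obtain the kernel of $\psi_N(D)$. The derivative in $\mu$ is $O(|x-y|\bra{N(x-y)}^{-4})$, because $N\rho\psi_N$ is a bump. So the kernel of $U(t)-\psi_N(D)$ is $O(\varepsilon N\bra{N(x-y)}^{-3})$, uniformly in $t$. This operator is therefore $O(\varepsilon)$ on $L^2$ and on $Y_N$. We have shown that $w$ satisfies the asserted estimates.

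\emph{Frequency localization.} Let $\Pi=\sum_{N/16\le M\le16N}P_M$ and $v=\Pi w$. Then $\Pi\psi_N(D)=\psi_N(D)$ and
\[L_\phi v=\Pi L_\phi w+[\Pi,\wt Q(a,\cdot)]w .\]
The commutator has norm $O(\varepsilon N^{n-2})$ on $L^2$, and it annihilates functions with spectrum in $\Sigma$. In view of \eqref{eq:interp}, it suffices to show that $w(t)$ lies within $O(N^{-2n})$ of such a function in $L^2$.

Fix $t$ and write $w(t)=\Op(b)h(t)$, where
\[\Op(b)h=\frac1{2\pi}\int e^{ix\xi}b(x,\xi)\wh h(\xi)\,d\xi,\qquad b=e^{i(t\omega+\Phi\rho)}(1+\beta).\]
We have $\Op(\px^{2n}b)=W_c(t)$ with $c=(\px+i\rho\phi)^{2n}(1+\beta)=O_{L^\infty_{t,x}}(1)$. By Lemma \ref{lem:W}(a), this operator is bounded on $L^2$ functions with spectrum in $\supp\psi_N$. Translating the symbol in $x$ conjugates the operator by a translation, and so preserves this bound.

Let $b'=\chi(16D_x/N)b$. Then $\Op(b')h(t)$ has spectrum in $\Sigma$. The kernel of $\chi(16D/N)$ has integral $1$, and all its higher moments vanish. By Taylor's formula, $b'-b$ is the convolution in $x$ of $\px^{2n}b$ with a measure of total variation $O(N^{-2n})$ that does not depend on $\xi$. Hence $\norm{\Op(b'-b)h(t)}_{L^2}\lesssim N^{-2n}$.
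\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Apply Lemma \ref{lem:approx} to each pair $(g_N,f_N)$ and sum. This gives a bounded linear map $\mathcal P:H^\sigma\times Y^\sigma\to X^\sigma$ such that
\[(g,f)\mapsto\big(\mathcal P(g,f)(0),\,L_\phi\mathcal P(g,f)\big)\]
differs from the identity of $H^\sigma\times Y^\sigma$ by $O(\varepsilon)$. Inverting it by a Neumann series, we obtain a solution satisfying \eqref{eq:linear}.

For uniqueness, let $v\in C(I;H^\sigma)$ satisfy $L_\phi v=0$ and $v(0)=0$. Then $v\in C^1(I;H^{\sigma-n})$. Up to sign, the transpose $L_\phi^t$ is an operator of the same form as $L_\phi$, and the substitution $(t,x)\mapsto(1-t,-x)$ preserves this form as well. So for $f\in C_c^\infty$ there is $w\in C(I;H^{n-\sigma})\cap C^1(I;H^{-\sigma})$ with $L_\phi^tw=f$ and $w(1)=0$. Integration by parts gives $\iint vf=0$. Hence $v=0$.

By \eqref{eq:linear} and density, it suffices to prove continuity in $\phi$ when $g$ and $f$ have bounded spectrum. After decreasing $\varepsilon$, we then have $v=\cS_\phi(g,f)\in X^{\sigma+2n}$. For $v'=\cS_{\phi'}(g,f)$,
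\[L_{\phi'}(v'-v)=\wt Q\big(S(t)(\phi'-\phi),v\big),\qquad (v'-v)(0)=0 .\]
By \eqref{eq:linear} and \eqref{eq:interp}, $\norm{v'-v}_{X^\sigma}\lesssim\norm{\phi'-\phi}_{L^2}\norm v_{X^{\sigma+2n}}$.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlinear}
Let $B$ be the real symmetric bilinear operator with symbol
\[\frac{q(\xi_1,\xi_2)}{\Omega(\xi_1,\xi_2)}\big(1-\chi(\xi_1)\big)\big(1-\chi(\xi_2)\big).\]
For smooth $u$,
\begin{equation}\label{eq:LB}
\cL B(u,u)=Q\big((1-P_1)u,(1-P_1)u\big)+2B(u,\cL u).
\end{equation}
Put $w=B(u,u)$ and $z=u-w$. Define
\begin{align*}
\mathcal C(u)&=R(u)-2B(u,\cN(u))+2Q(P_1w,u)+2Q(P_1u,w)-2Q(P_1w,w),\\
G_0(u)&=\mathcal C(u)-Q(P_1u,P_1u),\\
G(u)&=2Q(P_1z,z)+G_0(u).
\end{align*}
We have $Q(P_1u,u)=Q(P_1z,z)+Q(P_1w,u)+Q(P_1u,w)-Q(P_1w,w)$. Together with \eqref{eq:LB}, this gives
\begin{equation}\label{eq:NF}
\cL z-G(u)=\mathcal D-2B(u,\mathcal D),\qquad\text{where }\mathcal D=\cL u-\cN(u).
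\end{equation}

By \eqref{eq:div}, \eqref{eq:Omega} and \eqref{eq:E}, we can write $B(f,g)=B_0(Jf,Jg)$. Here $J=\px^{-1}(1-P_1)$, and $B_0$ has the symbol
\[b_0=\big(1-\chi(2|(\xi_1,\xi_2)|)\big)\,q_\flat/E,\qquad |\partial^\alpha b_0|\lesssim\bra{(\xi_1,\xi_2)}^{-|\alpha|}.\]
Using the variables $(\xi_1,\xi_1+\xi_2)$, we see that $P_NB_0(f_{N_1},g)$ has size $1$, with no restriction on the spectrum of $g$. The operator $J$ has size $1/N$ at frequency $N$, so both $J$ and $J\px=1-P_1$ have size $1$. Consequently
\begin{equation}\label{eq:Bsize}
\begin{gathered}
P_NB(f_{N_1},g_{N_2})\ \text{ has size }(N_1N_2)^{-1},\\
P_NB(f_{N_1},g)\ \text{ and }\ P_NB(f_{N_1},\px g)\ \text{ have size }N_1^{-1}\text{ as operators on }(f_{N_1},g).
\end{gathered}
\end{equation}

We call a $d$-linear map $\mathcal T$ \emph{tame from $X$ to $Y$} if, for every $s\ge s_n$,
\[\norm{\mathcal T(u_1,\dots,u_d)}_{Y^s}\lesssim\sum_i\norm{u_i}_{X^s}\prod_{k\ne i}\norm{u_k}_{X^{s_n}} .\]
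We use the same term for other pairs of scales.

\begin{lemma}[The normal form]\label{lem:B}
$B$ is tame from $X$ to $X$ and from $H$ to $H$. Moreover, $\norm{P_1B(f,g)}_{L^p}\lesssim\norm f_{H^{s_n}}\norm g_{H^{s_n}}$.
\end{lemma}

\begin{proof}
Let $N_1\le N_2$, so that the output frequency satisfies $N\lesssim N_2$. We claim that
\begin{equation}\label{eq:Bblock}
\norm{P_NB(u_{N_1},v_{N_2})}_{X_N}\lesssim N_2^{-1}c_{N_1}(u)\norm{v_{N_2}}_{X_{N_2}} .
\end{equation}
If $N\sim N_2$, put $u_{N_1}$ in $L^\infty_{t,x}$ and use \eqref{eq:Bsize} and \eqref{eq:basic}. If $N\ll N_2$, then $N_1\sim N_2$. For the norms $L^\infty_tL^2_x$, $L^\infty_xL^2_t$ and $L^4_xL^\infty_t$, the same argument gives a factor at most $N_2^{-2}N_2^{3/4}N_2^{1/4}$. For $L^2_xL^\infty_t$, put both functions in $L^4_xL^\infty_t$, which gives $N_2^{-2}N_2^{1/2}N_2^{1/4}$. This proves \eqref{eq:Bblock}.

Since $s\ge-\frac14$, we have $N^s\lesssim N_2^{s+1/4}$. A factor $N_2^{-3/4}$ remains, and it is summable over $N,N_1\lesssim N_2$. The proof for $H^s$ is the same. Finally, by \eqref{eq:Bsize},
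\[\norm{P_1B(f_{N_1},g_{N_2})}_{L^1}\lesssim(N_1N_2)^{-3/4}\norm f_{H^{s_n}}\norm g_{H^{s_n}} .\]
Summation and Bernstein's inequality give the last claim.
\end{proof}

A translation invariant $d$-linear operator $\mathcal T$ with $d\ge3$ is \emph{admissible} if, for all dyadic frequencies,
\[P_N\mathcal T(u_{1,N_1},\dots,u_{d,N_d})\quad\text{has size}\quad\frac{N_{\max}^{n-1}}{N_1\cdots N_d},\qquad N_{\max}=\max_iN_i .\]

\begin{lemma}\label{lem:adm}
$\mathcal C(u)$ is a finite sum of admissible operators evaluated at $(u,\dots,u)$.
\end{lemma}

\begin{proof}
By \eqref{eq:div} and \eqref{eq:Bsize}, the terms have the following sizes, where $d$ is the total degree:
\[
\begin{array}{lll}
R(u): & N_{\max}^{n+2-2d}, & d\ge3;\\[2pt]
B(u,Q(u,u)): & N_1^{-1}N_{\max}^{n-3}, & d=3;\\[2pt]
B(u,R(u)): & N_1^{-1}N_{\max}^{n+4-2d}, & d\ge4;\\[2pt]
Q(P_1w,u): & (N_1N_2)^{-1}N_3^{n-2}, & d=3;\\[2pt]
Q(P_1u,w): & (N_2N_3)^{-1}N_{\max}^{n-2}\ \text{ with }N_1\le2, & d=3;\\[2pt]
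Q(P_1w,w): & (N_1N_2N_3N_4)^{-1}N_{\max}^{n-2}, & d=4.
\end{array}
\]
In the last two lines we used that only $O(1)$ dyadic pieces of the second argument contribute to a given output frequency. Each entry is $\lesssim N_{\max}^{n-1}/(N_1\cdots N_d)$.
\end{proof}

\begin{lemma}[Cubic and higher terms]\label{lem:cubic}
An admissible operator $\mathcal T$ is tame from $X$ to $Y$, and
\begin{equation}\label{eq:Lp}
\norm{P_1\mathcal T(u_1,\dots,u_d)}_{L^p_xL^1_t}\lesssim\prod_i\norm{u_i}_{X^{s_n}} .
\end{equation}
For each $N$, the dyadic expansion of $P_N\mathcal T$ converges absolutely in $Y_N$.
\end{lemma}

\begin{proof}
Put the $d-3$ factors of lowest frequency in $L^\infty_{t,x}$. By \eqref{eq:basic}, $\sum_MM^{-1}\norm{u_M}_{L^\infty_{t,x}}\lesssim\norm u_{X^{s_n}}$. We are thus reduced to three factors $u_{N_1},v_{N_2},w_{N_3}$ with $N_1\le N_2\le N_3$, and to an operator of size $N_3^{n-2}/(N_1N_2)$. Let $\mathcal T_N$ be the output at frequency $N\lesssim N_3$, and put $c'_{N_3}=N_3^s\norm{w_{N_3}}_{X_{N_3}}$.

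\emph{High output: $N\sim N_3$.} Use $L^2_xL^\infty_t\times L^2_xL^\infty_t\times L^\infty_xL^2_t\to L^1_xL^2_t$. Then
\[N^s\norm{\mathcal T_N}_{Y_N}\lesssim N_3^{-2j}\frac{N_3^{n-2}}{N_1N_2}(N_1N_2)^{3/2}c_{N_1}(u)c_{N_2}(v)c'_{N_3}=\frac{(N_1N_2)^{1/2}}{N_3}c_{N_1}(u)c_{N_2}(v)c'_{N_3}.\]

\emph{Low output: $N\ll N_3$.} Now $N_2\sim N_3$. Use $L^2_xL^\infty_t\times L^\infty_xL^2_t\times L^\infty_xL^2_t\to L^2_xL^1_t$. Then
\begin{align*}
N^s\norm{\mathcal T_N}_{Y_N}&\lesssim N^{s+n/4}N_1^{1/2}N_3^{n-3-2j-s_n-s}c_{N_1}(u)c_{N_2}(v)c'_{N_3}\\
&=\Big(\frac{N_1}{N_3}\Big)^{1/2}\Big(\frac N{N_3}\Big)^{s+n/4}c_{N_1}(u)c_{N_2}(v)c'_{N_3}.
\end{align*}
In both cases we sum in $N_1$ and $N_2$, and then apply Schur's test in $(N,N_3)$, using $s+n/4\ge1$. This proves tameness and absolute convergence.

\emph{Proof of \eqref{eq:Lp}.} Again $N_2\sim N_3$. Let $\frac1r=\frac12-\frac1{2j}$, so that $\frac1p=\frac12+\frac1r$. By \eqref{eq:interp}, $\norm{v_{N_2}}_{L^r_xL^2_t}\le N_2^{-1-s_n}c_{N_2}(v)$. Using $L^2_xL^\infty_t\times L^r_xL^2_t\times L^\infty_xL^2_t\to L^p_xL^1_t$, we get
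\[\norm{\mathcal T_1}_{L^p_xL^1_t}\lesssim N_1^{1/2}N_3^{n-4-j-2s_n}c_{N_1}(u)c_{N_2}(v)c_{N_3}(w).\]
The exponent $n-4-j-2s_n$ equals $-\frac12$. Sum in $N_1$ and apply the Cauchy--Schwarz inequality in $N_2\sim N_3$.
\end{proof}

\begin{lemma}[Quadratic terms with a low frequency]\label{lem:quad}
Let $\zeta$ have spectrum in $[-2,2]$. Then, for all $s$,
\begin{equation}\label{eq:lowhigh}
\norm{Q(\zeta,v)}_{Y^s}\lesssim\norm\zeta_{L^p_xL^\infty_t}\norm v_{X^s}.
\end{equation}
Furthermore, $Q(P_1u,P_1v)$ is tame from $X$ to $Y$, and
\[\norm{P_1Q(P_1u,v)}_{L^p_xL^1_t}\lesssim\norm u_{X^{s_n}}\norm v_{X^{s_n}}.\]
\end{lemma}

\begin{proof}
The term $Q(\zeta,v_N)$ has size $N^{2j-1}$ and spectrum in $\{\bra\xi\sim N\}$. The exponent dual to $p$ is $2j$. By \eqref{eq:interp},
\[\norm{Q(\zeta,v_N)}_{Y_N}\lesssim N^{j-1}\norm\zeta_{L^p_xL^\infty_t}\norm{v_N}_{L^{2j}_xL^2_t}\le\norm\zeta_{L^p_xL^\infty_t}\norm{v_N}_{X_N}.\]
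This gives \eqref{eq:lowhigh}. The other two expressions involve only bounded frequencies. They are bounded in $L^1_xL^2_t$ by H\"older's inequality, and Bernstein's inequality completes the proof.
\end{proof}

Finally, we justify the normal form for rough solutions.

\begin{lemma}\label{lem:rough}
The nonlinearity $\cN$ extends continuously from functions with bounded spectrum to a map from $X^{s_n}$ to distributions. If $u\in X^{s_n}$ is a solution of \eqref{eq:main}, then $z=u-B(u,u)$ satisfies $\cL z=G(u)$.
\end{lemma}

\begin{proof}
Let $\norm f_Z=\sup_NN^{-2n}\norm{f_N}_{L^\infty_xL^1_t}$. Convergence in $Z$ implies convergence as distributions, and $Y^{s_n}\subset Z$ by Bernstein's inequality. So $R:X^{s_n}\to Z$ is continuous by Lemma \ref{lem:cubic}. By \eqref{eq:div},
\[\norm{P_NQ(u_{N_1},v_{N_2})}_{L^\infty_xL^1_t}\lesssim NN_{\max}^{2j-2}(N_1N_2)^{-j+1/4}c_{N_1}(u)c_{N_2}(v).\]
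Either $N_{\max}\sim N$, or $N_1\sim N_2$ and the factor on the right is $O(NN_{\max}^{-3/2})$. Hence $Q:X^{s_n}\times X^{s_n}\to Z$ is bounded. This proves the first claim.

Let $u$ be a solution and $u^M=P_{\le M}u$. Then $u^M$ is bounded, and $\cL u^M=P_{\le M}\cN(u)\in L^\infty_xL^1_t$. On bounded frequencies $B$ has a Schwartz kernel, so the product rule gives
\[\cL B(u^M,u^M)=Q\big((1-P_1)u^M,(1-P_1)u^M\big)+2B\big(P_{\le M}u,P_{\le M}\cN(u)\big).\]
Let $M\to\infty$. The left side converges by Lemma \ref{lem:B}, and the first term on the right by the bound on $Q$. The last term is a sum of operators that are admissible uniformly in $M$, and each of their dyadic pieces is independent of $M$ for large $M$. By the proof of Lemma \ref{lem:cubic} and dominated convergence, it tends to $2B(u,\cN(u))$, defined by its dyadic expansion. The remaining steps in the derivation of \eqref{eq:NF} use only the bilinearity of $Q$ on $X^{s_n}$.
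\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
By \eqref{eq:scaling}, it suffices to construct solutions on $I=[0,1]$ for data $u_0\in H^s$ with $\norm{u_0}_{H^{s_n}}<\varepsilon=\varepsilon(s)$. Scaling back then gives $T=\lambda^n$ and $\Xi=2/\lambda$, with $\lambda=\lambda(s,R_0)$.

\subsection*{The fixed point problem}
Put $\phi=P_1u_0$, $a=S(t)\phi$ and $\wt Q=2Q$. For real $u\in X^s$ let $z=u-B(u,u)$, and define
\begin{align}
\zeta&=-S(t)P_1B(u_0,u_0)+\int_0^tS(t-t')P_1G(u)(t')\,dt',\label{eq:zeta}\\
\Gamma(u)&=B(u,u)+\cS_\phi\big(u_0-B(u_0,u_0),\ 2Q(\zeta,z)+G_0(u)\big).\notag
\end{align}
The function $\Gamma(u)$ is real, by uniqueness in Proposition \ref{prop:linear}.

By \eqref{eq:low} and Lemmas \ref{lem:B}--\ref{lem:quad}, $\zeta$ is a continuous polynomial in $(u_0,u)\in H^{s_n}\times X^{s_n}$ with values in $L^p_xL^\infty_t$, without constant or linear terms. Now use \eqref{eq:lowhigh}, the same lemmas and Proposition \ref{prop:linear}. We find that $\Gamma(u)-\cS_\phi(u_0,0)$ is a finite sum of multilinear expressions in $(u_0,u)$ of degree at least two, which are tame with values in $X$, uniformly in $\phi$.

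For $0\le\vartheta\le1$ put $\norm u_\vartheta=\norm u_{X^{s_n}}+\vartheta\norm u_{X^s}$, and similarly for the data. Tame maps are bounded in these norms, uniformly in $\vartheta$. Choose $\vartheta>0$ so that $\norm{u_0}_\vartheta<\varepsilon$. If $\varepsilon\ll\delta\ll1$, depending on $s$ but not on $\vartheta$, then $\Gamma$ maps the ball $\norm u_\vartheta\le\delta$ to itself with Lipschitz constant at most $\frac12$. Its fixed point satisfies $\norm u_\vartheta\lesssim\norm{u_0}_\vartheta$. The same argument with $s=s_n$ and $\vartheta=0$ shows that $\Gamma$ has only one fixed point in a fixed small ball of $X^{s_n}$. In particular, the fixed point does not depend on $s$.

For fixed $u$, the map $u_0\mapsto\Gamma(u)$ is continuous, by \eqref{eq:linear} and the last assertion of Proposition \ref{prop:linear}. The contraction is uniform, so the fixed point depends continuously on $u_0$. When $\phi$ is fixed, $\Gamma$ is a continuous polynomial in $(u_0,u)$, and the implicit function theorem gives analyticity. Thus (b) and (c) hold for the fixed point.

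\subsection*{The fixed point is a solution}
Decrease $\varepsilon$ so that the construction also applies at regularity $\sigma=s_n+3n$. By continuity of the fixed point and Lemma \ref{lem:rough}, it suffices to treat $u_0\in H^\sigma$. Then $u\in X^\sigma$, and $z\in C^1(I;H^{s_n})$ satisfies
\[\cL z=2Q(a+\zeta,z)+G_0(u),\qquad z(0)=u_0-B(u_0,u_0).\]
Let $e=P_1z-a-\zeta$. The equation for $z$ reads $\cL z=G(u)-2Q(e,z)$. By \eqref{eq:zeta},
\[\cL e=-2P_1Q(e,z),\qquad e(0)=0 .\]
Only bounded frequencies occur here, so Gronwall's inequality in $L^2$ gives $e=0$. Hence $\cL z=G(u)$.

By Lemma \ref{lem:B}, the map $f\mapsto f-B(f,f)$ is a diffeomorphism near the origin of $H^{s_n}$. Therefore $u(0)=u_0$ and $u\in C^1(I;H^{s_n})$. Now \eqref{eq:NF} gives $\mathcal D=2B(u,\mathcal D)$ in $H^{s_n}$ at each time. As $u$ is small, $\mathcal D=0$. So $u$ solves \eqref{eq:main}.

\subsection*{Uniqueness}
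Let $u$ be a solution with small $X^{s_n}$ norm. By Lemma \ref{lem:rough}, $\cL z=G(u)$. Applying $P_1$ and Duhamel's formula, we get $P_1z=a+\zeta$ with $\zeta$ as in \eqref{eq:zeta}. Therefore $L_\phi z=2Q(\zeta,z)+G_0(u)$. Uniqueness in Proposition \ref{prop:linear} gives $u=\Gamma(u)$, so $u$ is the solution constructed above.

An arbitrary solution $u\in X^{s_n}(T)$ becomes small under \eqref{eq:scaling}. Let $c_N=c_N(u)$, computed on $[-T,T]$. For $N\ge2$ we have $P_Nu^\lambda=(u_{N/\lambda})^\lambda$. In $c_N(u^\lambda)$, the $L^2_xL^\infty_t$ term is scale invariant and the other three terms gain $\lambda^{3/2+s_n}$. Hence $c_N(u^\lambda)\le c_{N/\lambda}$ on $I$, once $\lambda^n\le T$. At frequency $1$, the $L^2_xL^\infty_t$ norm controls the other three. Thus
\[\norm{u^\lambda}_{X^{s_n}}\lesssim\sum_{M\le1/\lambda}(\lambda M)^{3/2}c_M+\Big(\sum_{M>1/\lambda}c_M^2\Big)^{1/2}\to0\qquad\text{as }\lambda\to0 .\]
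So two solutions that agree at one time agree near that time. By continuity they agree on $[-T,T]$. This completes the proof of Theorem \ref{thm:main}.

\section{Energy estimates}\label{sec:energy}
By Theorem \ref{thm:main}, the global results follow from bounds for $H^\infty$ solutions on bounded time intervals, in terms of the norm of the data. Rough data are then handled by approximation and finitely many applications of the local theorem.

\begin{proof}[Proof of Corollary \ref{cor:energy}]
Smooth solutions conserve $\norm u_{L^2}$ and $H(u)$. Consider a monomial of $h$ with $d$ factors and $k$ derivatives. By the H\"older and Gagliardo--Nirenberg inequalities, its integral is
\[O\big(\norm u_{L^2}^{d-\nu}\norm{\px^ju}_{L^2}^\nu\big),\qquad \nu=\frac{k+d/2-1}j .\]
We have $k\le2j-2$ if $d=2$, and $k\le2j+4-2d$ if $d\ge3$. So $\nu<2$, and the two conserved quantities control the $H^j$ norm. If $n=5$, then $s_n<0$, and conservation of the $L^2$ norm suffices.
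\end{proof}

From now on we consider \eqref{eq:5} with $a_2=2a_3$. Put $\theta=a_3/10$ and $\gamma=-(a_1+30\theta^2)/3$. Then
\begin{equation}\label{eq:pert}
\begin{gathered}
\pt u=\mathcal K_\theta(u)+\gamma\px(u^3),\\
\mathcal K_\theta(u)=\px^5u-10\theta u\px^3u-20\theta\px u\,\px^2u+30\theta^2u^2\px u .
\end{gathered}
\end{equation}
For $\kappa\ge1$ let $A_u=(\kappa^2-\px^2)^{-1/2}u\,(\kappa^2-\px^2)^{-1/2}$. The kernel of $(\kappa^2-\px^2)^{-1}$ is $g_\kappa(x-y)$, with $g_\kappa(x)=e^{-\kappa|x|}/(2\kappa)$. Since $g_\kappa^2=\kappa^{-1}g_{2\kappa}$,
\begin{equation}\label{eq:trace}
\tr(A_uA_v)=\frac1\kappa\int v\,(4\kappa^2-\px^2)^{-1}u\,dx .
\end{equation}
In particular, the Hilbert--Schmidt norms satisfy
\begin{equation}\label{eq:HS}
\norm{A_u}_{HS}\lesssim\kappa^{-5/4}\norm u_{H^{-1/4}},\qquad \norm{A_{\px v}}_{HS}\lesssim\kappa^{-1/2}\norm v_{L^2}.
\end{equation}

We use the following known fact; see \cite{KVZ} and \cite[Section 2.1]{BKV}. For $\kappa\ge1$, the perturbation determinant $\sum_{\ell\ge2}\frac{(-1)^\ell}\ell\tr A_v^\ell$ is conserved by real Schwartz solutions of the integrable equation $\pt v=\mathcal K_1(v)$ that are small in $H^{-1}$. Define
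\[\mathcal A_\kappa(u)=8\kappa^3\sum_{\ell\ge2}\frac{(-\theta)^{\ell-2}}\ell\tr A_u^\ell,\qquad \norm u_\kappa^2=4\kappa^3\tr A_u^2=\frac1{2\pi}\int\frac{4\kappa^2|\wh u|^2}{4\kappa^2+\xi^2}\,d\xi .\]
Take $v=\theta u$, differentiate at $t=0$ and use density. This shows that
\begin{equation}\label{eq:cons}
d\mathcal A_\kappa(u)[\mathcal K_\theta(u)]=0
\end{equation}
for all real $u\in H^\infty$ that are small in $H^{-1/4}$. For $\theta=0$ this identity is immediate.

\begin{proposition}\label{prop:energy}
There are $\delta_0>0$ and functionals $\mathcal E_\kappa$, $\kappa\ge1$, with the following property. If $u\in C(I;H^\infty)$ solves \eqref{eq:pert} and $\norm u_{X^{-1/4}}\le\delta_0$, then for all $t\in I$
\[\big|\mathcal E_\kappa(u(t))-\norm{u(t)}_\kappa^2\big|\lesssim\kappa^{-3/4},\qquad \big|\mathcal E_\kappa(u(t))-\mathcal E_\kappa(u(0))\big|\lesssim\kappa^{-5/4}.\]
\end{proposition}

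\begin{proof}
Write $c_N=c_N(u)$. Besides \eqref{eq:basic}, we have $\norm{u_N}_{L^\infty_xL^2_t}\le N^{-7/4}c_N$. Hence
\[\norm{u_N}_{L^6_{t,x}}^6\le\norm{u_N}^2_{L^\infty_xL^2_t}\norm{u_N}^4_{L^4_xL^\infty_t}\lesssim N^{-3/2},\]
so $\norm u_{L^6_{t,x}}\lesssim1$. Next let $N_1\le\dots\le N_5$ with $N_4\sim N_5$. Put the first factor in $L^2_xL^\infty_t$, the next two in $L^4_xL^\infty_t$ and the last two in $L^\infty_xL^2_t$. This gives
\begin{equation}\label{eq:quintic}
\norm{u_{N_1}\cdots u_{N_5}}_{L^1_{t,x}}\lesssim N_1^{3/2}(N_2N_3)^{1/2}N_5^{-7/2}c_{N_4}c_{N_5},
\end{equation}
and the same holds for spatial translates of the factors.

By \eqref{eq:cons},
\begin{equation}\label{eq:dA}
\frac d{dt}\mathcal A_\kappa(u)=8\gamma\kappa^3\sum_{\ell\ge1}(-\theta)^{\ell-1}\tr\big(A_u^\ell A_{\px(u^3)}\big).
\end{equation}

\emph{The terms $\ell\ge3$.} By \eqref{eq:HS}, their sum is $O(\kappa^{3-15/4-1/2}\norm{u(t)}_{L^6}^3)$. This is $O(\kappa^{-5/4})$ in $L^1(I)$.

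\emph{The term $\ell=2$.} We have
\[\tr(A_u^2A_v)=\iiint g_\kappa(y_1)g_\kappa(y_1-y_2)g_\kappa(y_2)\,u(x-y_1)u(x-y_2)v(x)\,dy_1dy_2dx .\]
The kernel has mass at most $\kappa^{-5}$. Take $v=\px(u^3)$ and decompose all five factors dyadically. The two largest frequencies are comparable, and the derivative costs at most $O(N_5)$. By \eqref{eq:quintic}, the $L^1(I)$ norm of this term is
\[\lesssim\kappa^{-2}\sum_{N_4\sim N_5}N_5^{1+5/2-7/2}c_{N_4}c_{N_5}\lesssim\kappa^{-2}.\]

\emph{The term $\ell=1$.} This term needs a correction. Let $\mathcal I_m(u_1,\dots,u_4)$ be the integral over $\R$ of the quadrilinear operator with symbol $m$, and let $\mathcal I_m(u)=\mathcal I_m(u,u,u,u)$. It depends only on the values of $m$ at points $\boldsymbol\xi=(\xi_1,\dots,\xi_4)$ with $\sum\xi_i=0$. By \eqref{eq:trace} and symmetrization, the term $\ell=1$ in \eqref{eq:dA} is $\mathcal I_{m_0}(u)$, where
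\[m_0=-\frac{i\gamma}2\sum_{k=1}^4f(\xi_k),\qquad f(\xi)=\frac{4\kappa^2\xi}{4\kappa^2+\xi^2}.\]
Let $e_2,e_3,e_4$ be the elementary symmetric functions of the $\xi_k$. When $\sum\xi_k=0$, we have $e_2=-\frac12|\boldsymbol\xi|^2$ and
\[\sum\xi_k^5=-5e_2e_3,\qquad \sum f(\xi_k)=4\kappa^2e_3\,\frac{e_4+4\kappa^2e_2-48\kappa^4}{\prod(\xi_k^2+4\kappa^2)} .\]
The first formula is Newton's identity. For the second, let $P(y)=\prod(y+\xi_k)=y^4+e_2y^2+e_3y+e_4$ and note that $\sum f(\xi_k)=2\kappa^2\sum_\pm(P'/P)(\pm2i\kappa)$. Define
\[m=\frac{4\gamma\kappa^2}5\cdot\frac{1-\chi(|\boldsymbol\xi|)}{|\boldsymbol\xi|^2}\cdot\frac{\xi_1\xi_2\xi_3\xi_4-2\kappa^2|\boldsymbol\xi|^2-48\kappa^4}{\prod(\xi_k^2+4\kappa^2)},\qquad \mathcal E_\kappa=\mathcal A_\kappa+\mathcal I_m .\]
Then $m_0+im\sum\xi_k^5=\chi(|\boldsymbol\xi|)m_0$ when $\sum\xi_k=0$. Therefore
\begin{equation}\label{eq:dI}
\mathcal I_{m_0}(u)+\frac d{dt}\mathcal I_m(u)=\mathcal I_{\chi(|\boldsymbol\xi|)m_0}(u)+4\mathcal I_m\Big(u,u,u,\px\big(Q_\flat(u,u)-\tfrac{a_1}3u^3\big)\Big).
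\end{equation}
The first term on the right is $O(\kappa^{-2})$, because $f(\xi)=\xi+O(\kappa^{-2})$ for $|\xi|\le2$.

On a dyadic block with frequencies $M_1\le M_2\le M_3\sim M_4=M$, the operator with symbol $m$ has size
\[\frac{\kappa^2}{M^2}\cdot\frac{(M_1+\kappa)(M_2+\kappa)(M+\kappa)^2}{(M_1+\kappa)^2(M_2+\kappa)^2(M+\kappa)^4}\le\frac1{M^2(M+\kappa)^2}.\]
Put the two lowest frequencies in $L^\infty_x$ and the other two in $L^2_x$. By \eqref{eq:basic},
\begin{equation}\label{eq:Im}
|\mathcal I_m(u(t))|\lesssim\sum_M\frac{M^{3/2}M^{1/2}}{M^2(M+\kappa)^2}\lesssim\kappa^{-2}\log(2\kappa).
\end{equation}

Now consider the last term of \eqref{eq:dI}. Let $M$ be the largest frequency among the four arguments of $\mathcal I_m$. Let $N\gtrsim M$ be the largest frequency among the five or six factors $u$; the second largest is comparable to $N$. The derivative $\px$, summed over the frequency of the fourth argument, costs $M$. The operator $Q_\flat$ costs $N^2$. The three lowest factors $u$ have frequency at most $M$. By \eqref{eq:quintic}, the quintic part has $L^1(I)$ norm
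\[\lesssim\sum_M\sum_{N\gtrsim M}\frac{MN^2}{M^2(M+\kappa)^2}M^{5/2}N^{-7/2}\lesssim\sum_M\frac1{(M+\kappa)^2}\lesssim\kappa^{-2}\log(2\kappa).\]
In the sextic part we put the fourth lowest factor in $L^\infty_{t,x}$. This costs $N^{3/4}$ in place of $N^2$, so the same bound holds.

Adding these contributions gives the second estimate of the proposition. The first follows from \eqref{eq:Im} and from $|\mathcal A_\kappa(u)-\norm u^2_\kappa|\lesssim\kappa^3\norm{A_u}_{HS}^3\lesssim\kappa^{-3/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $u_0\in H^\infty$ with $\norm{u_0}_{H^{-1/4}}\le R_0$, and let $T\ge1$. We must bound $\norm{u(t)}_{H^{-1/4}}$ on $[0,T]$ in terms of $R_0$ and $T$. By Section \ref{sec:proof}, there is $\varepsilon>0$ such that smooth data of $H^{-1/4}$ norm at most $\varepsilon$ have smooth solutions on $I$ with $X^{-1/4}$ norm at most $\delta_0$.

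Equation \eqref{eq:5} is invariant under \eqref{eq:scaling}. Let $\lambda$ be small, choose a dyadic $\kappa_0\sim\lambda^{-9/2}$, and put
\[\mathcal M(v)=\sum_{\kappa\ge\kappa_0\text{ dyadic}}\Big(\frac{\kappa_0}\kappa\Big)^{1/2}\norm v_\kappa^2\sim\int\Big(1+\frac{|\xi|}{\kappa_0}\Big)^{-1/2}|\wh v|^2\,d\xi\gtrsim\norm v_{H^{-1/4}}^2 .\]
Then
\[\mathcal M(u^\lambda(0))\lesssim\lambda^3(\kappa_0/\lambda)^{1/2}R_0^2\sim\lambda^{1/4}R_0^2 .\]
Let $k\le T\lambda^{-5}+1$ be a positive integer, and suppose that $\norm{u^\lambda(l)}_{H^{-1/4}}\le\varepsilon$ for $l=0,\dots,k-1$. Apply Proposition \ref{prop:energy} on each interval $[l,l+1]$, add the increments of $\mathcal E_\kappa$, and sum over $\kappa$. For $0\le t\le k$ this gives
\[\norm{u^\lambda(t)}_{H^{-1/4}}^2\lesssim\mathcal M(u^\lambda(0))+\kappa_0^{-3/4}+k\kappa_0^{-5/4}\lesssim\lambda^{1/4}R_0^2+T\lambda^{5/8}.\]
If $\lambda=\lambda(R_0,T)$ is small, then $\norm{u^\lambda(0)}_{H^{-1/4}}\le\varepsilon$, and the last bound yields $\norm{u^\lambda(t)}_{H^{-1/4}}\le\varepsilon$ on $[0,k]$. By induction on $k$, this holds on $[0,T\lambda^{-5}]$. Scaling back, we obtain $\norm{u(t)}_{H^{-1/4}}\lesssim\lambda^{-3/2}$ on $[0,T]$.

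For every $s\ge-\frac14$, the existence time in $H^s$ depends only on $s$ and the $H^{-1/4}$ norm. The theorem follows.
\end{proof}

\end{document}
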